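\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newcounter{thm}
\numberwithin{thm}{section}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{Theorem*}{Theorem}
\newtheorem*{Corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}
\newcommand{\spar}[1]{\medskip\refstepcounter{thm}\noindent\textbf{\thethm.}\label{#1}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aug}{Aug}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}
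\newcommand{\DM}{\mathbf{DM}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lgeom}{\mathrm{l.g.}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\kbar}{{\bar k}}
\newcommand{\Xbar}{\overline X}
\newcommand{\Fpbar}{\overline{\bF}_p}
\newcommand{\dbar}{\bar\partial}

\title[Locally geometric motivic augmentations]{Locally geometric motivic augmentations of curves are rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

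\begin{abstract}
Betts and Dan-Cohen extended the Weil height machine to the locally geometric augmentations of the motivic cochain algebra of a curve, and conjectured that in genus at least two these augmentations are in bijection with the rational points. We prove this for every hyperbolic curve in characteristic zero, using the local condition at a single place. In characteristic $p$ we prove it for every hyperbolic curve which is not geometrically defined over a finite field, and show that this exception is necessary.

It follows that motivic heights on curves of genus at least two over number fields have the full Northcott property, and that such a curve has only finitely many locally geometric augmentations. We also extend the height machine to varieties of any dimension. A key step is to show that homotopy classes of maps of motivic algebras inject under arbitrary extension of the base field.
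\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Grothendieck's section conjecture asks us to recover the rational points of a hyperbolic curve from its \'etale fundamental group. In \cite{BDC}, Betts and Dan-Cohen pose the same problem for a motivic invariant. Let $\DM(k)$ be the $\infty$-category of Voevodsky motives with rational coefficients over a field $k$. The cohomological motive $C^*(X)$ of a smooth $k$-variety $X$ is a commutative algebra in $\DM(k)$, and its \emph{augmentations}, taken up to homotopy, form a set
\[
\Aug(X/k)=\pi_0\Map_{\CAlg\DM(k)}(C^*(X),\one).
\]
Restriction to a rational point defines the \emph{augmentation map}
\[
\kappa\colon X(k)\to\Aug(X/k),
\]
whose values we call \emph{geometric}. When $k$ is a global field or an algebraic extension of one, an augmentation is \emph{locally geometric} if it becomes geometric over every completion $k_v$. These augmentations form a subset $\Aug(X/k)^\lgeom$.

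The main theorem of \cite{BDC} (Theorem 9.12) lifts Weil's height machine from $X(\kbar)$ to $\Aug(X_\kbar/\kbar)^\lgeom$, for $X$ a projective curve of positive genus over a global field. Over a number field, it is used to show that the image of $\Aug(X/k)^\lgeom$ in the augmentation set of the Jacobian is finite, provided that $X$ satisfies a rank hypothesis of Manin--Dem'janenko type \cite[Theorem 10.1]{BDC}. These results are first steps towards the following.

\begin{conjecture}[{\cite[Conjecture 1.3]{BDC}}]\label{conj}
For a smooth projective curve $X$ of genus $\ge2$ over a finitely generated field $k$, the map $\kappa\colon X(k)\to\Aug(X/k)^\lgeom$ is a bijection.
\end{conjecture}

Neither injectivity nor surjectivity is proved in \cite{BDC}, and we know of no later progress on either. (The subsequent paper \cite{DC} is concerned with the representability of truncated augmentation spaces.) Here we settle the conjecture. Call a curve, or a curve with marked points, \emph{geometrically constant} if $k$ has characteristic $p>0$ and the curve descends, over $\kbar$, to $\Fpbar$. In characteristic zero no curve is geometrically constant in this sense.

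\begin{Theorem*}[See \ref{thm:main} and \ref{cor:conj} below]
Let $X$ be a hyperbolic curve over an arbitrary field $k$, and assume that $X$ is not geometrically constant. Let $K/k$ be any separable extension. Then $\kappa$ is a bijection from $X(k)$ onto the set of augmentations in $\Aug(X/k)$ which become geometric over $K$.
\end{Theorem*}

Taking $K=k_v$ for a single place $v$ proves Conjecture \ref{conj} in characteristic zero, and for all curves which are not geometrically constant in characteristic $p$. For a geometrically constant curve the conjecture fails over a finite extension of $k$, as the next theorem shows.

\begin{Theorem*}[See \ref{thm:char0} and \ref{thm:charp} below]
Two distinct rational points $x,y$ of a hyperbolic curve $X$ over any field have the same augmentation if and only if $(X,x,y)$ is geometrically constant.
\end{Theorem*}

We also obtain the second conjecture of Betts and Dan-Cohen, and unconditional forms of their finiteness theorems.

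\begin{Corollary*}[See \ref{cor:arith} below]
Let $X$ be a smooth projective curve of genus $\ge2$ over a number field $k$. Then $\Aug(X/k)^\lgeom$ is finite, and so is every subset of $\Aug(X_\kbar/\kbar)^\lgeom$ of bounded height and degree. The motivic rational homotopy obstruction cuts out exactly $X(k)$ from $X(\bA_k)$, as predicted by \cite[Conjecture 1.7]{BDC}.
\end{Corollary*}

Finally, the height machine itself is not confined to curves.

\begin{Theorem*}[See \ref{thm:heights} below]
Let $k$ be a global field and $X/\kbar$ a smooth projective variety of any dimension. Then $\Aug(X/\kbar)^\lgeom=\kappa(X(\kbar))$. The Weil height $h_L$ lifts to this set, uniquely up to bounded functions, whenever a positive power of $L$ is pulled back from an abelian variety. It does so for every $L$ if $X$ embeds in a product of hyperbolic curves which are not geometrically constant.
\end{Theorem*}

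\subsection{Motivic results}
The main theorem has a short proof once two injectivity statements are known. Suppose that $\alpha\in\Aug(X/k)$ becomes $\kappa(x)$ over $K$. All conjugates of $x$ over $k$ then have the same augmentation, so $x$ is $k$-rational if $\kappa$ is injective. To conclude that $\alpha=\kappa(x)$ over $k$ we need the following.

\begin{Theorem*}[See \ref{thm:descent} below]
Two maps of commutative algebras in $\DM(k)$ which become homotopic over some field extension of $k$ are already homotopic.
\end{Theorem*}

No finiteness condition is imposed, and no motivic t-structure or vanishing conjecture is assumed. The proof reduces the question to a linear one: two augmentations $a,b$ of an algebra $A$ are homotopic as soon as the unit of $\one\otimes_{a,A,b}\one$ splits additively (Theorem \ref{thm:criterion}). One may think of this algebra as the ring of functions on a torsor under a unipotent group. An additive splitting is then a measure of mass one on the torsor, and we take its barycentre.

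For the injectivity of $\kappa$ in characteristic zero we use Hodge theory. If $\kappa(x)=\kappa(y)$, then some rational pro-unipotent path from $x$ to $y$ is a Hodge class. This forces the derivative of the Green's function of $x-y$ to annihilate the holomorphic differentials with values in the line bundles infinitesimally close to $\cO_X$. By analytic continuation it annihilates those with values in any non-trivial line bundle of degree zero, and Fourier analysis on the Jacobian gives a contradiction. In characteristic $p$ we use a theorem of Betts and Dogra and intersection theory on a surface instead.

\subsection{Further discussion}
Several ingredients have precedents. Theorem \ref{thm:criterion} is close in spirit to the theorem of Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW} that maps of commutative dg algebras in characteristic zero are homotopic once they are homotopic as associative maps. Averaging in torsors under unipotent groups appears in \cite{Yekutieli}, and the proof of Leray's theorem by the Eulerian idempotent is that of \cite{Patras}. Our specialisation argument (Theorem \ref{thm:special}) is a simple form of Deligne's tangential base points.

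On the Hodge side, the pointed Torelli theorem of Hain and Pulte \cite{Hain,Pulte} uses the \emph{integral} structure, which rational motives do not retain. Hain \cite{HainBi} computes the real periods of path torsors in depth two and proves that they are generically non-zero. Our argument must treat every pair of points, and it uses all depths. Its generating series are modelled on those of the elliptic polylogarithm \cite{BL}. The non-archimedean counterpart is the work of Betts and Dogra \cite{BD}, on which only our results in characteristic $p$ depend. The Frobenius argument for constant curves goes back to Soul\'e \cite{Soule}; see also \cite{Kahn}.

There is a weaker notion in \cite[\S13]{BDC}, that of a \emph{realisationwise} locally geometric augmentation. We do not prove that these come from rational points. We can only remove the rank hypothesis from the corresponding finiteness statement (Remark \ref{rem:realisationwise}).

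\subsection*{Structure and outline}
Section \ref{s:linear} is abstract and proves the linear criterion. After a review of motives in \S\ref{s:review}, we apply it to field extensions in \S\ref{s:fields}. In \S\ref{s:paths} we pass from homotopies to invariant paths, and \S\S\ref{s:zero}--\ref{s:p} determine the fibres of $\kappa$. The remaining theorems are deduced in \S\ref{s:main}.

\subsection*{Notations and conventions}
We use $\infty$-categories as in \cite{HA}, and write $h\cE$ for the homotopy category of $\cE$. Varieties are separated and of finite type. A \emph{hyperbolic curve} is a curve $X=\Xbar\smallsetminus D$, where $\Xbar$ is smooth, projective and geometrically connected of genus $g$, the divisor $D$ is \'etale over $k$, and $2g-2+\deg D>0$. Separable field extensions need not be algebraic. Whether a hyperbolic curve, with or without marked points, is geometrically constant does not change under field extension: it means that its point in the coarse moduli space is algebraic over $\bF_p$.

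\section{Preliminaries: A linear criterion for homotopy}\label{s:linear}

Throughout this section, $\cE$ is a presentably symmetric monoidal stable $\bQ$-linear $\infty$-category. Given augmentations $a,b$ of $A\in\CAlg\cE$, let
\[
P=\one\otimes_{a,A,b}\one .
\]
For $S\in\CAlg\cE$, the space $\Map(P,S)$ is the space of paths between the images of $a$ and $b$ in $\Map(A,S)$.

\begin{theorem}\label{thm:criterion}
The augmentations $a$ and $b$ are homotopic if and only if the unit $\one\to P$ has a retraction in $\cE$.
\end{theorem}

A homotopy is an algebra map $P\to\one$, so the condition is necessary. The converse is proved in paragraphs \ref{p:fil}--\ref{p:bary}.

\spar{p:fil}
Let $\Fil$ be the $\infty$-category of sequences $M_0\to M_1\to\cdots$ in $\cE$, and $\Gr$ that of $\bN$-graded objects, both with the Day convolution product. The associated graded functor $\gr\colon\Fil\to\Gr$ is symmetric monoidal \cite[\S3.2]{Rotation}, preserves limits and colimits, and is conservative. The functors $M\mapsto\colim M$ and $M\mapsto M_0$ from $\Fil$ to $\cE$ are symmetric monoidal as well. Their right adjoints are the constant functor $c$, which satisfies $c(\one)=\one$, and the functor $\iota(E)=(E\to0\to0\to\cdots)$. Both right adjoints are therefore lax symmetric monoidal.

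\begin{lemma}[Leray]\label{lem:leray}
Let $H$ be a commutative Hopf algebra in $h\Gr$ with $H_0=\one$, with unit $\eta$ and counit $\epsilon$. Then the convolution logarithm
\[
\log(\id)=\sum_{r\ge1}\frac{(-1)^{r-1}}r(\id-\eta\epsilon)^{*r}
\]
is an idempotent, and $H$ is the free commutative algebra in $h\Gr$ on its image $W$.
\end{lemma}

\begin{proof}
Write $e=\log(\id)$, let $m$ be the multiplication, and write $H=\one\oplus\overline H$. All the series below are finite in each degree. For a commutative algebra $S$ in $h\Gr$, the logarithm is a bijection from the maps $\phi\colon H\to S$ which are unital to the maps $\delta\colon H\to S$ which vanish in degree $0$. The map $\phi$ is multiplicative precisely when
\[
\phi\circ m=(\phi\otimes\epsilon)*(\epsilon\otimes\phi)
\]
in the convolution algebra $\Hom(H\otimes H,S)$. The two factors commute, and precomposition with a coalgebra map respects convolution. Taking logarithms, the condition becomes $\delta\circ m=\delta\otimes\epsilon+\epsilon\otimes\delta$. This says that $\delta$ kills the product map $\overline H\otimes\overline H\to H$.

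In particular $e$ kills this product map. On the other hand, the restriction of $\id-e$ to $\overline H$ factors through it. So a map $\delta$ vanishing in degree $0$ kills the product map if and only if $\delta=\delta\circ e$. Thus $e$ is idempotent. It has an image $W$, because $h\cE$ is triangulated with countable sums. Since $\log\phi=\phi\circ e$ for an algebra map $\phi$, we have shown that restriction to $W$ is a bijection from algebra maps $H\to S$ to $\Hom(W,S)$.
\end{proof}

By $\bQ$-linearity, the homotopy orbits $(W^{\otimes r})_{h\Sigma_r}$ are the coinvariants in $h\Gr$. So the free algebra of the lemma is also the image of the $\infty$-categorical free algebra $\Sym W$.

\spar{p:torsor}
Define a commutative algebra in $\Fil$ by
\[
\widetilde A=c(A)\times_{\iota(A)}\iota(\one)=(\one\to A=A=\cdots).
\]
Its colimit is $A$. Composing $\widetilde A\to c(A)$ with $c(a)$ and $c(b)$ gives augmentations $\tilde a$ and $\tilde b$. Put
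\[
G=\one\otimes_{\tilde a,\widetilde A,\tilde a}\one,\qquad
B=\one\otimes_{\tilde a,\widetilde A,\tilde b}\one .
\]
Then $G_0=B_0=\one$ and $\colim B=P$. As $G$ corepresents a loop space, it is a commutative Hopf algebra in $h\Fil$. Sending two paths $p,q$ from $\tilde a$ to $\tilde b$ to the loop $p^{-1}q$ defines an algebra map $d\colon G\to B\otimes B$. Its $B$-linear extension along the first factor,
\[
B\otimes G\to B\otimes B,
\]
is an equivalence, since it corepresents $(p,q)\mapsto(p,p^{-1}q)$. The projection $p_0\colon\gr B\to\one$ onto degree $0$ is a map of commutative algebras. Applying $\gr$ and changing base along $p_0$, we obtain an equivalence of commutative algebras
\begin{equation}\label{eq:grtorsor}
(p_0\otimes\id)\circ\gr d\colon\ \gr G\xrightarrow{\ \sim\ }\gr B .
\end{equation}

\spar{p:log}
Write $G=\one\oplus\overline G$. Since $\overline G_0=0$, we have $(\overline G^{\otimes r})_n=0$ for $n<r$. The sum and the product of the objects $\overline G^{\otimes r}$ therefore agree, and we can define
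\[
e\colon G\to\prod_{r\ge1}\overline G^{\otimes r}\simeq\bigoplus_{r\ge1}\overline G^{\otimes r}\to G .
\]
The components of the first map are the reduced iterated coproducts, and those of the second are $(-1)^{r-1}/r$ times the iterated products. Then $\gr e$ is the idempotent of Lemma \ref{lem:leray} for $H=\gr G$. Let $V$ be the limit of the tower $\cdots\xrightarrow{e}G\xrightarrow{e}G$, with its projection $V\to G$. Since $\gr$ preserves limits, $\gr V\to\gr G$ is the inclusion of the image of $\gr e$. Hence $\Sym(\gr V)\to\gr G$ is an equivalence.

\spar{p:bary}
Now suppose that $\one\to P$ has a retraction. By adjunction it gives a map $\lambda\colon B\to c(\one)=\one$ in $\Fil$ with $\lambda_0=\id$. The unit of $\Gr$ is concentrated in degree $0$, so $\gr\lambda=p_0$ in $h\Gr$. The composite
\[
V\to G\xrightarrow{\ d\ }B\otimes B\xrightarrow{\lambda\otimes\id}B
\]
induces an algebra map $\Sym V\to B$. Its associated graded is the composite of $\Sym(\gr V)\to\gr G$ with \eqref{eq:grtorsor}, because these two algebra maps agree on $\gr V$. It is therefore an equivalence. Passing to colimits gives $P\simeq\Sym(\colim V)$. A free algebra has an augmentation, and an augmentation of $P$ is a homotopy from $a$ to $b$. This proves Theorem \ref{thm:criterion}.\qed

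\begin{corollary}\label{cor:split}
Let $R\in\CAlg\cE$, and suppose that its unit has a retraction in $\cE$. Then for all $A,S\in\CAlg\cE$, the map
\[
\pi_0\Map_{\CAlg\cE}(A,S)\to\pi_0\Map_{\CAlg\cE}(A,S\otimes R)
\]
is injective.
\end{corollary}

\begin{proof}
Replacing $(\cE,A,R)$ by $(\Mod_S\cE,S\otimes A,S\otimes R)$, we may assume that $S=\one$. If $a$ and $b$ have the same image, there is an algebra map $P\to R$. Its composite with the retraction $R\to\one$ splits the unit of $P$.
\end{proof}

\section{Review of rational motivic algebras}\label{s:review}

\spar{p:facts}
For a scheme $S$, let $\DM(S)$ be the $\infty$-category of motives over $S$ with rational coefficients. We use the six operations and the following standard facts, for which see \cite[Parts 3--4]{CD}, \cite{MVW} and \cite{Voevodsky}.
\begin{enumerate}
\item[(a)] Over a field $k$, the motives $M(Y)(n)$ with $Y$ smooth and $n\in\bZ$ are compact, dualisable, and generate $\DM(k)$. If $f\colon Y\to\Spec k$ is the structure map, then $C^*(Y)=f_*\one$ is the dual of $M(Y)$. Its formation commutes with field extension.
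\item[(b)] Motivic cohomology takes filtered limits of schemes with affine transition maps to colimits.
\item[(c)] Pullback along a finite purely inseparable field extension is an equivalence. For a finite separable extension $K/k$ there is a trace $C^*(\Spec K)\to\one$, whose composite with the unit is $[K:k]$.
\item[(d)] For $Y$ regular, $H^1(Y,\bQ(1))=\cO(Y)^\times\otimes\bQ$ and $H^2(Y,\bQ(1))=\Pic(Y)\otimes\bQ$. For $Y$ smooth and projective over a field, $\Hom(\one,M(Y))=\mathrm{CH}_0(Y)\otimes\bQ$.
\item[(e)] If $i$ is the closed point of the spectrum of a discrete valuation ring, then $i^!\one\simeq\bQ(-1)[-2]$.
\end{enumerate}

\spar{p:RK}
For a field extension $q\colon\Spec K\to\Spec k$, put $R_{K/k}=q_*\one\in\CAlg\DM(k)$. By (a), $q_*$ preserves colimits and $q_*q^*S\simeq S\otimes R_{K/k}$. So for commutative algebras $A,S$ in $\DM(k)$ we have
\begin{equation}\label{eq:adj}
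\Map(q^*A,q^*S)\simeq\Map(A,S\otimes R_{K/k}).
\end{equation}
By (a) and (b), $K\mapsto R_{K/k}$ takes filtered unions to colimits, and $R_{k(t)/k}$ is the colimit of the algebras $C^*(U)$ over the non-empty open subsets $U\subseteq\bA^1_k$.

\spar{p:abelian}
Suppose that $x,y\in X(k)$ satisfy $\kappa(x)=\kappa(y)$. By (d), the ratio $u(x)/u(y)$ is a root of unity for every $u\in\cO(X)^\times$. If $f\colon X\to A$ is a morphism to an abelian variety, then $f(x)$ and $f(y)$ agree in $\mathrm{CH}_0(A)\otimes\bQ$, so $f(x)-f(y)$ is a torsion point.

\section{Augmentations under extension of the base field}\label{s:fields}

\begin{theorem}\label{thm:descent}
Let $K/k$ be any field extension. For all $A,S\in\CAlg\DM(k)$, base change
\[
\pi_0\Map(A,S)\to\pi_0\Map(A_K,S_K)
\]
is injective. In particular, $\Aug(X/k)\to\Aug(X_K/K)$ is injective for every smooth $k$-variety $X$.
\end{theorem}

By \eqref{eq:adj} and Corollary \ref{cor:split}, it is enough to prove the following.

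\begin{proposition}
The unit $\one\to R_{K/k}$ has a retraction in $\DM(k)$.
\end{proposition}

\begin{proof}
For a finite extension this follows from \ref{p:facts}(c).

Next let $K=k(t)$. For a finite set $Z$ of closed points of $\bA^1$, let $Q_Z$ be the cofibre of $\one=C^*(\bA^1)\to C^*(\bA^1\smallsetminus Z)$. By Mayer--Vietoris, the natural map $\bigoplus_{z\in Z}Q_{\{z\}}\to Q_Z$ is an equivalence. So the cofibre of $\one\to R_{K/k}$ is the direct sum of all the $Q_{\{z\}}$. The connecting map to $\one[1]$ vanishes on each summand, because $\bA^1\smallsetminus\{z\}$ has a rational point. Hence it vanishes, and the unit splits.

In general, choose a well-ordered chain $(K_i)_{i\le\mu}$ from $K_0=k$ to $K_\mu=K$, in which $K_{i+1}$ is generated over $K_i$ by one element and unions are taken at limit ordinals. Put $R_i=R_{K_i/k}$. The map $R_i\to R_{i+1}$ is the pushforward of $\one\to R_{K_{i+1}/K_i}$, so it has a retraction by the cases already treated. At a limit ordinal $j$ we have $R_j=\colim_{i<j}R_i$. The spaces $T_i=\Map_{\DM(k)}(R_i,\one)$ thus form a tower in which every map $T_j\to\lim_{i<j}T_i$, for $j>0$, is surjective on $\pi_0$. Model the tower by Kan complexes so that these maps are fibrations. They are then surjective on vertices, and the identity in $T_0$ lifts to $T_\mu$ by transfinite induction.
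\end{proof}

The same method lets us specialise a geometric augmentation.

\begin{theorem}\label{thm:special}
Let $X$ be a smooth variety over an algebraically closed field $k$. If $\alpha\in\Aug(X/k)$ becomes geometric over some extension of $k$, then $\alpha$ is geometric.
\end{theorem}

\begin{proof}
Suppose that $\alpha_K=\kappa(x)$ with $x\in X(K)$. By Theorem \ref{thm:descent} we may assume that $K$ is finitely generated over $k$. We induct on its transcendence degree; in degree zero, $K=k$. Otherwise spread $x$ out to a morphism $U\to X$, with $U$ a smooth variety with function field $K$. Let $S$ be the spectrum of the local ring of $U$ at a point of codimension one, with generic point $j\colon\Spec K\to S$ and closed point $i\colon\Spec F\to S$.

Both $\alpha$ and the point $x\in X(S)$ give augmentations of the pullback of $C^*(X)$ to $S$. They become homotopic after applying $j^*$, that is, after composing with $\one\to j_*\one$. Applying $i^*$, we see that $\alpha_F$ and $\kappa(x_F)$ become homotopic after composing with $\one\to i^*j_*\one$. In the triangle
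\[
\bQ(-1)[-2]\simeq i^!\one\to\one\to i^*j_*\one
\]
the first map lies in $H^2(F,\bQ(1))=0$, so the second has a retraction. Corollary \ref{cor:split} gives $\alpha_F=\kappa(x_F)$, and $F$ has smaller transcendence degree than $K$.
\end{proof}

\section{Realisations and invariant paths}\label{s:paths}

\spar{p:real}
We work in one of two settings. In the \emph{Hodge setting}, $k=\bC$ and $\cE(S)=\Ind D^b\mathrm{MHM}(S)$, where $\mathrm{MHM}$ denotes mixed Hodge modules. In the \emph{\'etale setting}, $k$ is finitely generated of characteristic $p\ne\ell$ and $\cE(S)=\Ind D^b_c(S,\bQ_\ell)$. In both there are symmetric monoidal realisation functors of $\infty$-categories $\DM(S)\to\cE(S)$, for $k$-varieties $S$, which commute with the six operations on constructible objects. See \cite{Tubach} for the first, and \cite{Ayoub}, \cite{CDet} and \cite[\S2.1]{RS} for the second.

Let $f\colon X\to\Spec k$ be a hyperbolic curve. The algebra $C^*(X)$ realises to $A=f_*\one$, and $\kappa(x)$ realises to the augmentation $a_x\colon f_*\one\to f_*x_*\one=\one$. Let $\cU\subset\cE(X)$ be the thick subcategory generated by the objects $f^*N$ with $N$ dualisable.

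\begin{lemma}\label{lem:fibre}
If $\kappa(x)=\kappa(y)$, then $x^*$ and $y^*$ are equivalent as symmetric monoidal functors on $\cU$.
\end{lemma}

\begin{proof}
The functor $\Phi\colon\Mod_A\cE(k)\to\cE(X)$ given by $\Phi(M)=f^*M\otimes_{f^*A}\one$ is symmetric monoidal, and its right adjoint is induced by $f_*$. By the projection formula, the unit of this adjunction is an equivalence on $A\otimes N$ for $N$ dualisable. So $\Phi$ restricts to a symmetric monoidal equivalence from the thick subcategory generated by these modules onto $\cU$. The composite $x^*\Phi$ is extension of scalars along $a_x$, which depends only on the homotopy class of $a_x$.
\end{proof}

\spar{p:canonical}
Let $V_n$ be the local system on $X$ whose fibre at $z$ is
\[
\bQ[\pi_1(X;x,z)]/I^{n+1},
\]
where $I$ is the augmentation ideal. In the \'etale setting we take instead the completed $\bQ_\ell$-linear span of the pro-$\ell$ paths on $X_\kbar$, modulo $I^{n+1}$. We have $V_0=\one$, truncation maps $V_{n+1}\to V_n$, and coproducts $V_{m+n}\to V_m\otimes V_n$.

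In the Hodge setting, Hain and Zucker \cite[\S\S3--4]{HZ} make $V_n$ an admissible variation of mixed Hodge structure with constant weight-graded pieces. The maps just listed are morphisms of variations, and the constant path $1\in V_{n,x}$ is a Hodge class of type $(0,0)$. Admissible variations are the smooth mixed Hodge modules, up to shift \cite{Saito}, so $V_n\in\cU$. In the \'etale setting, $V_n$ is a lisse sheaf whose $I$-adic graded pieces come from $\Spec k$, so again $V_n\in\cU$. Here the constant path is Galois-invariant.

A \emph{pro-unipotent path} from $x$ to $y$ is a grouplike element of $\varprojlim_n V_{n,y}$.

\begin{proposition}\label{prop:path}
If $\kappa(x)=\kappa(y)$, there is a pro-unipotent path $\gamma$ from $x$ to $y$ which is a rational Hodge class of type $(0,0)$ in the Hodge setting, and is Galois-invariant in the \'etale setting.
\end{proposition}

\begin{proof}
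Lemma \ref{lem:fibre} gives isomorphisms $V_{n,x}\cong V_{n,y}$ of mixed Hodge structures or of Galois representations. They are compatible with truncations and coproducts, and are the identity for $n=0$. Let $\gamma$ be the image of the constant path.
\end{proof}

\section{The augmentation map in characteristic zero}\label{s:zero}

\begin{theorem}\label{thm:char0}
For a hyperbolic curve $X$ over a field $k$ of characteristic zero, $\kappa\colon X(k)\to\Aug(X/k)$ is injective.
\end{theorem}

The proof takes up the rest of this section. Suppose that $\kappa(x)=\kappa(y)$. By Theorem \ref{thm:descent}, this equality holds over a finitely generated field of definition of $(X,x,y)$. Embedding that field in $\bC$, we may assume that $k=\bC$. Let $\gamma$ be the path given by Proposition \ref{prop:path}.

\spar{p:S}
Let $E^\bullet_{\log}$ be the complex of smooth forms on $\Xbar$ with logarithmic poles along $D$. Thus $E^{1,0}_{\log}$ is the space of smooth sections of $\Omega^1_{\Xbar}(D)$. By Chen's theorem, the algebra
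\[
\mathcal A=\varinjlim_n\Hom(V_{n,y},\bC)
\]
consists of the functions on $\pi_1(X;x,y)$ given by homotopy-invariant iterated integrals of forms in $E^1_{\log}$. By the definition of the Hodge filtration \cite{Hain,HZ}, such an integral lies in $F^1\mathcal A$ if each of its terms contains a form from $E^{1,0}_{\log}$. So evaluation on $\gamma$ is an algebra homomorphism $\mathcal A\to\bC$ which commutes with complex conjugation and kills $F^1\mathcal A$.

Let $\widetilde X$ be the universal cover, with base point $\tilde x$ over $x$. Its fibre over $y$ is $\pi_1(X;x,y)$. Let $\cS$ be the set of smooth functions $F$ on $\widetilde X$ whose restriction to this fibre lies in $\mathcal A$ and takes the value $F(\tilde x)$ on $\gamma$.

\begin{lemma}\label{lem:S}\leavevmode
\begin{enumerate}
\item $\cS$ is a $\bC$-algebra, stable under complex conjugation.
\item If a function $F$ on $X$ pulls back to an element of $\cS$, then $F(x)=F(y)$.
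\item Let $\xi=\sum_iP_i\xi_i$ be a closed form on $\widetilde X$, where $\xi_i\in E^{1,0}_{\log}$ and each $P_i$ is a polynomial in primitives of closed forms in $E^1_{\log}$. Then every primitive of $\xi$ lies in $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two parts follow from the properties of $\gamma$ just listed. For the third, the shuffle formula writes each $P_i$ as a linear combination of iterated integrals starting at $x$. So $\int_{\tilde x}\xi$ is a homotopy-invariant iterated integral, each of whose terms ends in some $\xi_i$. Its restriction to the fibre over $y$ lies in $F^1\mathcal A$ and is killed by $\gamma$.
\end{proof}

\spar{p:genus0}
\textbf{Genus zero.}
We may assume that $0,1,\infty\in D$. By Lemma \ref{lem:S}(3), the functions $\log z$, $\log(1-z)$ and $\mathrm{Li}_2(z)$ lie in $\cS$. Hence so do $\log|z|$, $\log|1-z|$ and the Bloch--Wigner function
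\[
\operatorname{Im}\mathrm{Li}_2(z)+\arg(1-z)\log|z| .
\]
These three are single-valued, so each takes the same value at $x$ and at $y$. The first two give $y\in\{x,\bar x\}$. The third is positive on the upper half-plane and negative on the lower one \cite[\S I.3]{Zagier}. So $x=y$.

\spar{p:green}
\textbf{Positive genus.}
Now assume that $g\ge1$, and suppose for a contradiction that $x\ne y$. Let $G$ be a real Green's function for $x-y$. It is harmonic on $\Xbar\smallsetminus\{x,y\}$, and $\partial\dbar G$ is a non-zero multiple of the current $\delta_x-\delta_y$. The form $\dbar G$ is antimeromorphic, with simple poles at $x$ and $y$. The integral
\[
\Lambda(\phi)=\int_{\Xbar}\phi\wedge\dbar G\qquad(\phi\in E^{1,0}_{\log})
\]
converges absolutely, and is continuous for uniform convergence of sections of $\Omega^1_{\Xbar}(D)$.

A form $\phi\in E^{1,0}_{\log}$ is integrable, so defines a current on $\Xbar$. Its Hodge decomposition reads
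\[
\phi=\theta+\partial u,
\]
where $\theta$ is a holomorphic form on $\Xbar$ and $u$ is a distribution which is smooth on $X$. We have $\Lambda(\theta)=0$ by Stokes' theorem. The singular supports of $u$ and $G$ are disjoint, so we may integrate by parts and obtain
\begin{equation}\label{eq:green}
\Lambda(\phi)=C\cdot\bigl(u(x)-u(y)\bigr)
\end{equation}
for a constant $C$ independent of $\phi$.

\begin{lemma}\label{lem:formal}
Let $\tau$ be an antiholomorphic $1$-form on $\Xbar$. Let $\phi=\sum_{n\ge0}\phi_nt^n$ be a formal series with coefficients in $E^{1,0}_{\log}$ which satisfies $\dbar\phi+t\tau\wedge\phi=0$ on $X$. Then $\Lambda(\phi_n)=0$ for all $n$.
\end{lemma}

\begin{proof}
All operations on series, including conjugation, are applied to the coefficients. Write $\phi=\theta+\partial u$ as above. Let $T$ and $\Theta$ be primitives of $\tau$ and $\theta$ on $\widetilde X$. Lemma \ref{lem:S} shows that $T$ and the coefficients of $\Theta$ lie in $\cS$. Put
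\[
H=e^{tT}(u+\Theta).
\]
Then
\begin{equation}\label{eq:dH}
\partial H=e^{tT}\phi,\qquad
\partial\overline H=e^{t\overline T}\bigl(\psi+t\,\overline\Theta\,\bar\tau\bigr),
\quad\text{where }\psi=\partial\bar u+t\bar u\bar\tau .
\end{equation}
The equation for $\phi$ says that $\dbar\partial H=0$. So the coefficients $H_n$ are harmonic on $\widetilde X$, and the forms $\partial H_n$ and $\partial\overline H_n$ are holomorphic, hence closed.

The coefficients of $\psi$ are smooth $(1,0)$-forms on $X$. We claim that they lie in $E^{1,0}_{\log}$. Take a disc with coordinate $z$ centred at a point of $D$, and branches of $T$ and $\Theta$ on it. Then $H_n$ is a distribution on the disc, and by \eqref{eq:dH} we have $\partial H_n=h(z)\,dz/z$ as currents, with $h$ smooth. Being holomorphic away from $0$, the function $h$ is holomorphic. The distribution
\[
H_n-h(0)\log|z|^2-\int\frac{h(z)-h(0)}z\,dz
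\]
is killed by $\partial$, so it is an antiholomorphic function. Hence $\partial\overline H_n$ is meromorphic with at most a simple pole. The claim follows from $\psi=e^{-t\overline T}\partial\overline H-t\,\overline\Theta\,\bar\tau$.

By \eqref{eq:dH} and the claim, Lemma \ref{lem:S}(3) applies to both $\partial H_n$ and $\partial\overline H_n$. Now $H_n$ is the sum of a primitive of the first and the conjugate of a primitive of the second, so $H_n\in\cS$. Therefore the coefficients of $u=e^{-tT}H-\Theta$ lie in $\cS$. By Lemma \ref{lem:S}(2) they agree at $x$ and $y$, and we conclude by \eqref{eq:green}.
\end{proof}

For an antiholomorphic $1$-form $\tau$, let $L_\tau\in\Pic^0(\Xbar)$ be the trivial smooth line bundle with the holomorphic structure $\dbar+\tau$. Put
\[
\Gamma_\tau=H^0\bigl(\Xbar,\Omega^1_{\Xbar}(D)\otimes L_\tau\bigr)
=\{\phi\in E^{1,0}_{\log}:\dbar\phi+\tau\wedge\phi=0\text{ on }X\}.
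\]

\begin{lemma}\label{lem:entire}
If $L_\tau$ is non-trivial, then $\Lambda$ vanishes on $\Gamma_\tau$.
\end{lemma}

\begin{proof}
The operator $\dbar+t\tau$ defines a holomorphic line bundle $\mathcal L$ on $\Xbar\times\bC$, where $t$ is now the coordinate on $\bC$. By Grauert's theorem, the direct images $R^0$ and $R^1$ of $\Omega^1_{\Xbar}(D)\otimes\mathcal L$ on $\bC$ are coherent. By Serre duality we have $H^1(\Xbar,\Omega^1_{\Xbar}(D)\otimes L_\tau)=0$. So $R^1$ vanishes near $t=1$, and the fibre of $R^0$ at $1$ is $\Gamma_\tau$.

Since $\bC$ is Stein, any element of $\Gamma_\tau$ is the value $\phi(1)$ of a global section of $R^0$. Such a section is a smooth family $\phi(t)\in\Gamma_{t\tau}$ which is entire in $t$. Its Taylor series $\sum\phi_nt^n$ converges uniformly at $t=1$ and satisfies the hypothesis of Lemma \ref{lem:formal}. Hence $\Lambda(\phi(1))=\sum\Lambda(\phi_n)=0$.
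\end{proof}

\spar{p:fourier}
Choose $\tau$ with $L_\tau$ non-trivial. By Riemann--Roch, $\Gamma_\tau$ has dimension $g-1+\deg D$, which is positive because $X$ is hyperbolic and $g\ge1$. Fix a non-zero $\phi\in\Gamma_\tau$.

Embed $\Xbar$ in its Jacobian $J$, and let $\chi$ be the restriction to $\Xbar$ of a continuous character of the compact torus $J(\bC)$. Then $\dbar\chi=-\sigma\chi$ for an antiholomorphic $1$-form $\sigma$. Multiplication by $\chi$ is an isomorphism $L_\tau\cong L_{\tau+\sigma}$, and $\chi\phi\in\Gamma_{\tau+\sigma}$. Lemma \ref{lem:entire} gives
\[
\int_{\Xbar}\chi\,\phi\wedge\dbar G=0\qquad\text{for all }\chi .
\]
By the Stone--Weierstrass theorem, the functions $\chi$ span a dense subspace of the continuous functions on $\Xbar$. So the integrable form $\phi\wedge\dbar G$ vanishes almost everywhere. But $\phi$ and $\dbar G$ each have only finitely many zeros. This contradiction proves Theorem \ref{thm:char0}.\qed

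\section{The augmentation map in positive characteristic}\label{s:p}

\begin{theorem}\label{thm:charp}
Let $X$ be a hyperbolic curve over a field $k$ of characteristic $p>0$, and let $x,y\in X(k)$ be distinct. Then $\kappa(x)=\kappa(y)$ if and only if $(X,x,y)$ is geometrically constant.
\end{theorem}

By Theorem \ref{thm:descent}, both conditions are unaffected by enlarging $k$ or by passing to a field of definition. We may thus assume that $k$ is finitely generated and that $D$ consists of rational points $d_1,\dots,d_n$. Sufficiency is proved in paragraph \ref{p:frob}, and necessity in paragraphs \ref{p:pgenus0}--\ref{p:surface}.

\spar{p:frob}
\textbf{Constant curves.}
We may assume that $k=\bF_q$. The $q$-power Frobenius commutes with finite correspondences and with products. It therefore induces a monoidal endomorphism $F$ of the identity functor of Voevodsky's category of effective motives, compatible with shifts. This category embeds fully faithfully in $\DM(k)$. The endomorphism $F$ acts as $1$ on $\one$, as $q$ on $\bQ(1)$, and as the Frobenius endomorphism of the Jacobian $J$ on the sheaf $J_\bQ=J\otimes\bQ$.

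Write $M(X)=\one\oplus\widetilde M$. We have $M(\Xbar)=\one\oplus J_\bQ\oplus\bQ(1)[2]$ by \cite[\S3.4]{Voevodsky}, so the Gysin triangle shows that $\widetilde M$ is an iterated extension of $J_\bQ$ and shifts of $\bQ(1)$. On $N=J_\bQ^{\otimes a}(b)$, the endomorphism $F$ is killed by a rational polynomial whose roots have absolute value $q^{a/2+b}$. If $a,b\ge0$ are not both zero, $F-1$ is therefore invertible on $N$. By naturality, $F-1$ kills every map $\one[j]\to N$, so all such maps vanish. Hence $\Hom(\one[j],\widetilde M^{\otimes r})=0$ for all $j\in\bZ$ and $r\ge1$.

Dually, with $A=C^*(X)$, the unit $\one\to A^{\otimes r}$ induces an equivalence on mapping spectra into $\one$ for every $r\ge0$. The algebra $P=\one\otimes_{\kappa(x),A,\kappa(y)}\one$ is the geometric realisation of the bar construction $A^{\otimes\bullet}$, so the same is true of $\one\to P$. In particular this map has a retraction, and $\kappa(x)=\kappa(y)$ by Theorem \ref{thm:criterion}.

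\spar{p:pgenus0}
\textbf{Genus zero.}
From now on, suppose that $\kappa(x)=\kappa(y)$. If $g=0$, choose a coordinate $z$ with $\infty\in D$. By \ref{p:abelian}, $(x-d)/(y-d)$ is a root of unity for every finite $d\in D$. So the M\"obius transformation $z\mapsto(x-z)/(y-z)$ takes $x$, $y$ and all of $D$ into $\bP^1(\Fpbar)$, as required.

\spar{p:BD}
In positive genus we use the following theorem of Betts and Dogra \cite[\S1.3]{BD}. Let $X$ be a hyperbolic curve over a finite extension of $\bQ_p$, with rational points $x,y$, and let $\ell\ne p$. Suppose given a regular proper model of $\Xbar$ with reduced nodal special fibre, in which $D$ extends to an \'etale divisor disjoint from $x$ and $y$. Suppose also that every smooth rational component of the geometric special fibre meets the other components and $D$ in at least two points. \emph{Then there is an inertia-invariant $\bQ_\ell$-pro-unipotent path from $x$ to $y$ if and only if $x$ and $y$ reduce to the same component.}

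We transfer one implication to equal characteristic by the usual deformation argument.

\begin{lemma}\label{lem:BD}
Consider a stable curve over $\Fpbar[[s]]$ with smooth generic fibre and marked points $d_1,\dots,d_n,x,y$, where $2g-2+n>0$. Suppose that, on the generic fibre punctured at the $d_i$, there is a Galois-invariant $\bQ_\ell$-pro-unipotent path from $x$ to $y$. Then $x$ and $y$ reduce to the same component.
\end{lemma}

\begin{proof}
The special fibre descends, together with its nodes and their branches, to a finite field $\bF$. Its universal deformation has base $W(\bF)[[t_1,\dots,t_m]]$, where the $i$th node has equation $uv=t_i$ for $1\le i\le r$. Put
\[
T=\Spec W(\Fpbar)[[t_1,\dots,t_m]][1/t_1\cdots t_r].
\]
The universal curve is smooth over $T$. The torsors of pro-$\ell$ paths from $x$ to $y$ on its punctured geometric fibres form a locally constant pro-sheaf \cite[XIII, \S4]{SGA1}. So $\pi_1(T)$ acts on the pro-unipotent paths. The divisors $t_i=0$ have generic characteristic zero, so Abhyankar's lemma \cite[XIII, \S5]{SGA1} gives $\pi_1(T)=\widehat\bZ^{(p')}(1)^r$.

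Our curve is classified by a local homomorphism to $\Fpbar[[s]]$. Let $e_i$ be the valuation of the image of $t_i$, for $i\le r$. The image of the Galois group of $\Fpbar((s))$ in $\pi_1(T)$ is
\[
\{(e_1a,\dots,e_ra):a\in\widehat\bZ^{(p')}(1)\}.
\]
Now define a curve over $W(\bF)$ by $t_i\mapsto p^{e_i}$ for $i\le r$ and $t_i\mapsto0$ for $i>r$. It has the same special fibre, and its inertia group has the same image in $\pi_1(T)$. So it has an inertia-invariant path from $x$ to $y$.

Suppose that $x$ and $y$ lie on different components. In the minimal desingularisation of this $p$-adic stable curve, every component then contains at most one of $x$ and $y$. By stability, every smooth rational component meets the other components and the $d_i$ in at least two points. This contradicts the theorem quoted in \ref{p:BD}.
\end{proof}

\spar{p:spread}
\textbf{Positive genus.}
Suppose that $g\ge1$ and that $(X,x,y)$ is not geometrically constant. By \ref{p:abelian}, the class of $x-y$ in the Jacobian of $\Xbar$ is torsion. By Proposition \ref{prop:path}, there is a Galois-invariant pro-unipotent path from $x$ to $y$.

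Spread $(\Xbar,d_1,\dots,d_n,x,y)$ out to a smooth curve with disjoint sections over a smooth $\bF_p$-variety $S$ with function field $k$. The Galois group of $k$ surjects onto $\pi_1(S)$, so the path is invariant under $\pi_1(S)$. The class of $x-y$ is torsion over all of $S$. The moduli map of the marked family is non-constant, so it remains non-constant on some curve in $S_{\Fpbar}$. Pull back to a finite cover of this curve and apply stable reduction. We obtain a stable marked curve over a smooth projective curve $C/\Fpbar$, with smooth generic fibre and non-constant moduli map. If the unmarked generic fibre is isotrivial, we choose the cover so that it is the base change of a curve $X_0/\Fpbar$.

By Lemma \ref{lem:BD}, the sections $x$ and $y$ meet the same component of every fibre.

\spar{p:surface}
Let $\cY\to C$ be the minimal desingularisation of this stable curve. A multiple of $x-y$ is linearly equivalent to a vertical divisor, and $x-y$ has degree zero on every vertical component. Hence $(x-y)^2=0$. The two sections are disjoint, so
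\[
x^2+y^2=0 .
\]
Let $\cY\to\cZ$ be the contraction to the relatively minimal model, which is semistable. Let $x',y'$ be the images of $x,y$. Every section of $\cZ$ has self-intersection $\le0$, and the inequality is strict unless $\cZ=X_0\times C$. Indeed, on the product, the graph of $h\colon C\to X_0$ has self-intersection $(2-2g)\deg h$. In the non-isotrivial case, strict negativity is a theorem of Szpiro \cite{Szpiro} for $g\ge2$. For $g=1$, the self-intersection is $-\frac1{12}$ times the degree of the minimal discriminant, and this degree is positive because the $j$-invariant has a pole.

Since $x^2\le x'^2\le0$ and $y^2\le y'^2\le0$, all four numbers vanish. Thus $\cZ=X_0\times C$. Moreover no point of $x'$ is blown up in $\cY$, so the images of the other marked sections are disjoint from $x'$. If $g\ge2$, then $x'^2=0$ shows that $x'$ is a constant section. If $g=1$, we make it constant by a translation. The other marked sections are then maps $C\to X_0$ which miss a point, so they are constant too. This contradicts the non-constancy of the moduli map, and proves Theorem \ref{thm:charp}.\qed

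\section{Locally geometric augmentations and Weil heights}\label{s:main}

\subsection{Rational points}
We prove the main theorem in a form which allows morphisms as well as points. Call a smooth $k$-variety $X$ \emph{admissible} if $X_\kbar$ has a locally closed embedding in a product of hyperbolic curves, none of which is geometrically constant. By Theorems \ref{thm:char0} and \ref{thm:charp}, applied to each factor, $\kappa$ is injective on the points of an admissible variety over any extension of $k$.

\begin{theorem}\label{thm:main}
Let $K/k$ be a separable field extension, and let $X,Y$ be smooth $k$-varieties with $X$ admissible. Let $\phi\colon C^*(X)\to C^*(Y)$ be a map in $\CAlg\DM(k)$ whose base change to $K$ is homotopic to $f^*$ for some morphism $f\colon Y_K\to X_K$. Then $f$ is defined over $k$, and it is the unique $k$-morphism with $\phi\simeq f^*$.
\end{theorem}

\begin{proof}
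Let $\Omega$ be an algebraic closure of $K$. If two morphisms $f_1,f_2\colon Y_\Omega\to X_\Omega$ induce homotopic maps of algebras, then $\kappa(f_1(z))=\kappa(f_2(z))$ for every $z\in Y(\Omega)$. Hence $f_1=f_2$. This gives uniqueness.

For $\sigma\in\Aut(\Omega/k)$, the conjugate $f^\sigma$ induces the conjugate of $\phi_\Omega$. This is $\phi_\Omega$ again, because $\phi$ is defined over $k$. So $f^\sigma=f$. The minimal field of definition of the graph of $f$ is therefore contained in $K$ and fixed by $\Aut(\Omega/k)$. The fixed field of this group is purely inseparable over $k$, while $K/k$ is separable. So $f$ is defined over $k$. Now $\phi$ and $f^*$ are two maps over $k$ which become homotopic over $K$, and Theorem \ref{thm:descent} shows that they are homotopic.
\end{proof}

Taking $Y=\Spec k$ gives the following.

\begin{corollary}\label{cor:conj}
Let $X$ be an admissible $k$-variety, for instance a hyperbolic curve which is not geometrically constant. Let $(k_v)_v$ be any non-empty family of separable extensions of $k$. Then $\kappa$ is a bijection from $X(k)$ onto the set of augmentations which become geometric over every $k_v$.
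\end{corollary}

\begin{remark}
The completions of a global field are separable over it. For general finitely generated fields, \cite{BDC} does not specify the places to be used in Conjecture \ref{conj}. The corollary shows that the choice is immaterial in characteristic zero. In characteristic $p$ it applies, for example, to completions at divisorial valuations, which are separable by excellence.

A geometrically constant curve acquires two distinct constant points over a finite extension of $k$. Over that extension $\kappa$ is not injective, by Theorem \ref{thm:charp}. In particular, Conjecture \ref{conj} fails over $\bF_q(t)$ for every curve of genus $\ge2$ defined over $\bF_q$ with at least two $\bF_q$-points.
\end{remark}

\subsection{The height machine}

\begin{theorem}\label{thm:heights}
Let $k$ be a global field and $X/\kbar$ a smooth projective variety. Then
\[
\Aug(X/\kbar)^\lgeom=\kappa(X(\kbar)).
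\]
Let $\Pic^\kappa(X)\subseteq\Pic(X)$ be the subgroup of line bundles whose Weil height has a representative which is constant on the fibres of $\kappa$. There is a unique homomorphism
\[
\Pic^\kappa(X)\to\frac{\{\text{functions }\Aug(X/\kbar)^\lgeom\to\bR\}}{\{\text{bounded functions}\}}
\]
lifting the Weil height machine, and it is natural in $X$. The group $\Pic^\kappa(X)$ contains every line bundle a positive power of which is pulled back from an abelian variety. If $X$ is admissible, then $\Pic^\kappa(X)=\Pic(X)$.
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{thm:special}. It identifies functions on $\Aug(X/\kbar)^\lgeom$ with functions on $X(\kbar)$ which are constant on the fibres of $\kappa$, and this identification respects boundedness. Existence, uniqueness and naturality thus follow from the classical height machine \cite[Theorem 2.3.8]{BG}.

Suppose that $L^{\otimes m}\cong f^*M$ with $m>0$, where $f$ is a morphism to an abelian variety. The Weil height of $L$ is represented by $\frac1m\hat h_M\circ f$, with $\hat h_M$ the N\'eron--Tate height. This function is constant on the fibres of $\kappa$ by \ref{p:abelian}, since $\hat h_M$ is invariant under torsion translations. If $X$ is admissible, the fibres of $\kappa$ are single points.
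\end{proof}

On a curve of positive genus, every line bundle has a positive power pulled back from the Jacobian. So we recover the height machine of \cite[Theorem 9.12]{BDC}. Some restriction on $L$ is needed in general: all points of $\bP^1$ have the same augmentation, so $\Pic^\kappa(\bP^1)=0$.

\subsection{Finiteness}
Let $X$ be a smooth projective curve over a number field $k$. Following \cite{BDC}, a subset of $\Aug(X_\kbar/\kbar)^\lgeom$ has \emph{bounded degree} if its elements come from sets $\Aug(X_{k'}/k')^\lgeom$ with $[k':k]$ bounded. It has \emph{bounded height} if $h_L$ is bounded above on it for an ample $L$. The set $X(\bA_k)^{\mathrm{MRH}}$ consists of the adelic points $(x_v)$ for which some $\alpha\in\Aug(X/k)$ has $\alpha_{k_v}=\kappa(x_v)$ at every place $v$.

\begin{corollary}\label{cor:arith}
Suppose that $X$ has genus $\ge2$. Then:
\begin{enumerate}
\item every subset of $\Aug(X_\kbar/\kbar)^\lgeom$ of bounded height and degree is finite;
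\item $\Aug(X/k)^\lgeom$ is finite;
\item $X(\bA_k)^{\mathrm{MRH}}=X(k)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Corollary \ref{cor:conj} and Theorem \ref{thm:heights}, a set as in (1) is the image of a set of algebraic points of bounded height and degree, so Northcott's theorem applies. Part (2) follows from Corollary \ref{cor:conj} and Faltings' theorem \cite{Faltings}. For (3), let $(x_v)$ be an adelic point witnessed by $\alpha$. Then $\alpha=\kappa(x)$ for some $x\in X(k)$, and Theorem \ref{thm:char0} over $k_v$ gives $x_v=x$ for every $v$. The other inclusion is immediate.
\end{proof}

\begin{remark}\label{rem:realisationwise}
Suppose that $X$ has genus $\ge2$ and a rational point, with Abel--Jacobi map $\iota\colon X\to J$. Grant the compatibility between realisations and Kummer maps set up in \cite[\S11]{BDC}, which we have not used elsewhere. Then the realisationwise locally geometric augmentations have finite image in $\Aug(J/k)=J(k)\otimes\bQ$, with no hypothesis on ranks.

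Indeed, for such an $\alpha$, write $m\,\iota(\alpha)=\kappa(Q)$ with $m>0$ and $Q\in J(k)$. At a place $v\mid p$ there is a point $x_v\in X(k_v)$ such that $m\,\iota(x_v)$ and $Q$ have the same Kummer class in $H^1(k_v,V_pJ)$. They therefore differ by a torsion point. So $\iota(x_v)$ is an algebraic point in the division group of $J(k)$, and its class in $J(\kbar)\otimes\bQ$ is $\iota(\alpha)$. The curve meets this division group in a finite set, by the theorems of Faltings \cite{Faltings} and Raynaud \cite{Raynaud}.
\end{remark}

\end{document}
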